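# The size of the escaping set of an arbitrary entire function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the escaping set of every transcendental entire function of finite order has Hausdorff dimension 2, and that the escaping set of every transcendental entire function has packing dimension 2. The same holds for the Julia set unless there is a multiply connected Fatou component. We also find the sharp growth condition that forces the escaping set to have positive area. Nothing is assumed about zeros, singular values or regularity of growth.

## 1. Introduction

Let $f$ be a transcendental entire function, with iterates $f^n$, Julia set $J(f)$ and escaping set $I(f)=\{z: f^n(z)\to\infty\}$. Put $M(r)=\max_{|z|=r}|f(z)|$. The *fast escaping set* $A(f)\subset I(f)$ consists of the points $z$ such that $|f^{n+l}(z)|\ge M^n(R)$ for some $l$ and all $n$, where $R$ is large and fixed. The Eremenko–Lyubich class $\mathcal B$ consists of the functions with bounded set of singular values.

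McMullen [15] proved that $J(\lambda e^z)$ has Hausdorff dimension 2 and that $J(\sin(\alpha z+\beta))$ has positive area, in both cases by studying escaping points. Much later work asks how general these two phenomena are.

### Known results

*Hausdorff dimension.* Barański [2] and Schubert [17] proved dimension 2 for functions of finite order in $\mathcal B$. Bergweiler, Karpińska and Stallard [8] proved $\dim_H I(f)\ge 1+1/q$ under condition (1.1) below, provided $f$ is in $\mathcal B$ or has a logarithmic tract. Without such a tract, dimension 2 was known under special hypotheses. Bergweiler and Karpińska [7] assume
$$C_1\log M(r)\le \log M(C_3r)\le C_2\log M(r)$$
with constants $C_i>1$. Sixsmith [19] treats functions of genus zero whose zeros lie in a sector of opening less than $\pi$.

*Packing dimension.* Rippon and Stallard [16] proved $\dim_P J(f)=2$ for $f\in\mathcal B$. Bergweiler [3] proved $\dim_P(I(f)\cap J(f))=2$ if $\log\log M(r)/\log\log r\to\infty$ and all Fatou components are simply connected.

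*Area.* Positive area was proved under hypotheses on tracts, on zeros or on $f'/f$ in [1, 4, 5, 18]. In particular, Bergweiler and Chyzhykov [5] treated functions of completely regular growth with most zeros near finitely many rays. Their work led to the question whether order less than $1/2$ forces positive area [9, Question 9.18]. Bergweiler and Cui [6] recently gave counterexamples of every positive order. This leaves the question whether any growth condition suffices.

### New results

Let $A^*(f)$ be the set of $z\in A(f)$ whose orbit $z_n=f^n(z)$ satisfies
$$|z_nf'(z_n)/f(z_n)|\ge2\qquad\text{for all large }n.$$
By [18, Theorem 3.1], an escaping point with this property lies in $J(f)$ or in a multiply connected Fatou component. So lower bounds for the size of $A^*(f)$ always apply to $A(f)$ and $I(f)$. They apply to $A(f)\cap J(f)$ if all Fatou components are simply connected.

**Theorem A.** *If $f$ is a transcendental entire function of finite order, then $\dim_H A^*(f)=2$. More generally, if $q\ge1$ and*
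$$\log\log M(r)\le(\log r)^{q+o(1)}\qquad(r\to\infty),\tag{1.1}$$
*then $\dim_H A^*(f)\ge1+1/q$.*

**Theorem B.** *For every transcendental entire function, $\dim_P A^*(f)=2$.*

**Corollary.** *If $\dim_P J(f)<2$, or if $f$ has finite order and $\dim_H J(f)<2$, then $f$ has a multiply connected Fatou component.*

The exception occurs: Bishop [11] constructed functions of finite order with $\dim_H J(f)=\dim_P J(f)=1$. The bound $1+1/q$ is sharp for every $q$, even among functions with finitely many singular values [14].

For the result on area, put $e_0=1$ and $e_{n+1}=\exp e_n$.

**Theorem C.** *Let $\varepsilon:[1,\infty)\to(0,1]$ be nonincreasing, and consider the condition*
$$\log\log M(r)=O(\varepsilon(r)\log r)\qquad(r\to\infty).\tag{1.2}$$

*(i) If $\sum_n\varepsilon(e_n)<\infty$, then $A^*(f)$ has positive area for every transcendental entire $f$ satisfying (1.2). In fact,*
$$\int_{\{1<|z|<r\}\setminus A^*(f)}\frac{dA(z)}{|z|^2}=o(\log r).$$

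*(ii) If $\sum_n\varepsilon(e_n)=\infty$ and $\varepsilon(r)\ge1/\log\log r$ for large $r$, then there is a transcendental entire $f$ satisfying (1.2) for which $I(f)$ has area zero.*

The lower bound in (ii) is only a normalization, since $\sum_{n\ge2}1/\log\log e_n$ converges.

Part (i) applies whenever $\log M(r)\le r^{1/\log\cdots\log r}$ for large $r$, with any fixed number of logarithms. Part (ii), with $\varepsilon=1/(n+1)$ on $[e_n,e_{n+1})$, gives a function of order zero whose escaping set has area zero.

### Method

Near a point of maximum modulus we compare $f$ with a monomial, as in Wiman–Valiron theory and its subharmonic form in [10]. We ask for the comparison only in mean, so it holds on much larger discs. These discs carry many inverse branches. Choosing branches at random, we show that orbits can avoid all radii where the growth is irregular.

For area we count preimages instead of estimating distortion, an idea of Bergweiler [4]. Combined with the convexity of $\log M(e^x)$, this gives a majorant for the density of orbits that loses nothing under iteration.

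The example in (ii) develops the construction in [6] and uses a covering argument as in [12]. The series in Theorem C also appears in [1, 12], where it measures the excess of the growth over order $1/2$.

## 2. Two estimates

Write $z=e^{2\pi w}$ and put
$$F(w)=\frac1{2\pi}\log f(e^{2\pi w}),\qquad u=\operatorname{Re}F,\qquad L(w)=F'(w)=\frac{zf'(z)}{f(z)}.$$
Away from the zeros of $f(e^{2\pi w})$, the map $F$ is well defined from the cylinder $\mathcal C=\mathbb C/\mathrm i\mathbb Z$ to itself. Put
$$B(x)=\max_{\operatorname{Re}w=x}u(w)=\frac1{2\pi}\log M(e^{2\pi x}),\qquad a(x)=B'_+(x).$$
The function $B$ is convex and strictly increasing, and $B(x)/x\to\infty$. Hence $a$ is nondecreasing and tends to $\infty$. Also, $xa(x)-B(x)$ is nondecreasing for $x>0$ and eventually positive. So for large $x$,
$$9x\le B(x)\le B(0)+xa(x),\qquad a(x)\le B(x+1),\qquad B(x)/x\ \text{is increasing}.\tag{2.1}$$
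If $x$ is large and $\operatorname{Re}F^n(w)\ge B^n(x)$ for all $n$, then $e^{2\pi w}\in A(f)$.

For each $x$, fix $w_x$ with $\operatorname{Re}w_x=x$, $0\le\operatorname{Im}w_x<1$ and $u(w_x)=B(x)$. We write $D(p,r)$ for open discs and $c,C$ for positive absolute constants, which may change from line to line.

**Lemma 1.** *Let $x\in\mathbb R$ and $s>0$. Put*
$$\alpha=a(x),\qquad\beta=a(x+2s)-a(x-2s),\qquad v(w)=u(w)-B(x)-\alpha(\operatorname{Re}w-x).$$
*Then $f(e^{2\pi w})$ has at most $C\beta s$ zeros in $D(w_x,s)$, and*
$$\int_{D(w_x,s)}\Big(\frac{|v|}s+|L-\alpha|\Big)\,dA\le C\beta s^2.$$

*Proof.* For $|\operatorname{Re}w-x|\le2s$ we have
$$v(w)\le B(\operatorname{Re}w)-B(x)-\alpha(\operatorname{Re}w-x)\le2s\beta.$$
So $h(\zeta)=2s\beta-v(w_x+2s\zeta)$ is nonnegative and superharmonic in the unit disc, with $h(0)=2s\beta$. By the Poisson–Jensen formula,
$$h(\zeta)=h_0(\zeta)+\sum_b\frac1{2\pi}\log\Big|\frac{1-\bar b\zeta}{\zeta-b}\Big|,$$
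where $h_0\ge0$ is harmonic and $b$ runs over the rescaled zeros. Setting $\zeta=0$ shows that at most $C\beta s$ of them satisfy $|b|<1/2$.

Each term $H$ on the right satisfies
$$\int_{|\zeta|<1/2}(H+|\nabla H|)\,dA\le CH(0).$$
For $h_0$ and for $|b|\ge3/4$, this follows from Harnack's inequality in $|\zeta|<3/4$. For $|b|<3/4$, the integral is uniformly bounded and $H(0)\ge c$. Now sum over the terms, undo the scaling, and use $|\nabla v|=|L-\alpha|$. ∎

The second estimate is a form of Littlewood's inequality.

**Lemma 2.** *If $y=\operatorname{Re}\zeta$ is large and $B(X)>y$, then*
$$\sum_{w\in\mathcal C:\ F(w)=\zeta}(X-\operatorname{Re}w)^+\le B(X)-y+e^{-y}.$$

*Proof.* Put $r=e^{2\pi X}$, $M=M(r)$ and $b=e^{2\pi\zeta}$, so that $|b|<M$. The function $g=M(f-b)/(M^2-\bar bf)$ is holomorphic and bounded by 1 on $|z|\le r$. Jensen's formula gives
$$\sum_{f(z)=b}\log^+\frac r{|z|}\le-\log|g(0)|=\log\frac M{|b|}+O\Big(\frac1{|b|}\Big),$$
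where the implied constant depends only on $f(0)$. Divide by $2\pi$. ∎

## 3. Inverse branches and a random Cantor set

Let $\eta\in(0,1/7)$ be a small absolute constant, fixed in the proof of Lemma 3. For an integer $j$, a *window at level $j$* is an interval $[x-2s,x+2s]\subset[j,j+1]$ such that
$$a(x+2s)\le(1+\eta)\,a(x-2s)\quad\text{and}\quad\alpha s\ge1/\eta,\qquad\text{where }\alpha=a(x).$$
Put $\Omega_j=\overline{D(j,2)}$. Since $s\le1/4$, the disc $D(w_x,s)$ of the window lies in $\Omega_j$.

**Lemma 3.** *For every window at a sufficiently large level $j$, there is a finite family of at least $c(\alpha s)^2$ holomorphic maps $\phi:\Omega_k\to D(w_x,s)$, with $k=k(\phi)\in\mathbb N$, having the following properties.*

*(a) $F\circ\phi$ is the identity modulo $\mathrm i\mathbb Z$, and*
$$\frac{|\zeta-\zeta'|}{2\alpha}\le|\phi(\zeta)-\phi(\zeta')|\le\frac{2|\zeta-\zeta'|}\alpha .$$

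*(b) $\phi(\Omega_k)\subset D(p_\phi,10/\alpha)$, where the discs $D(p_\phi,40/\alpha)$ are disjoint subsets of $D(w_x,s)$.*

*(c) $B(j)\le k<B(j+1)$ and $k\le2\alpha j$.*

*(d) At most $5\alpha$ of the maps have the same value of $k$.*

We call these maps the *branches* of the window.

*Proof.* For small $\eta$, the disc $D(w_x,s)$ contains at least $2c(\alpha s)^2$ disjoint discs $D(p,40/\alpha)$, with $c$ independent of $\eta$. In Lemma 1 we have $\beta\le\eta\alpha$. Hence at most $C\eta\alpha s$ of these discs contain a zero of $f(e^{2\pi w})$. Discard them.

On each remaining disc, the function
$$\Psi=\frac{|v|}{\alpha s}+\frac{|L-\alpha|}\alpha$$
is subharmonic. Its integral over $D(w_x,s)$ is at most $C\eta s^2$. If $\Psi>1/2$ somewhere in $\overline{D(p,20/\alpha)}$, then its integral over $D(p,40/\alpha)$ is at least $\alpha^{-2}$. This happens for at most $C\eta(\alpha s)^2$ discs, which we also discard. Fix $\eta$ so small that at least $c(\alpha s)^2$ discs remain.

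On such a disc, choose the branch of $F$ with $0\le\operatorname{Im}F(p)<1$. Then
$$|F(w)-F(w')-\alpha(w-w')|\le\tfrac12\alpha|w-w'|\qquad\text{on }\overline{D(p,20/\alpha)}.$$
So $F$ is injective there, and its image contains $D(F(p),10)$. Let $k=\lfloor u(p)\rfloor$, and let $\phi$ be the inverse of $F$ on $\Omega_k\subset D(F(p),4)$. This gives (a) and (b).

Since $|v(p)|\le\alpha s/2$, $\alpha s\ge7$ and $a(x-2s)\ge\frac78\alpha$, we have
$$B(x-2s)\le B(x)-\tfrac74\alpha s\le u(p)-1\le k\le B(x+s).$$
Also, $B(x+s)\le B(0)+\frac87\alpha(j+1)\le2\alpha j$. This proves (c).

For fixed $k$, the points $\phi(k)$ are distinct solutions of $F(w)=k$ in $\mathcal C$, with real part at most $x+s$. By Lemma 2 with $X=x+2s$, their number is at most
$$\frac{B(x+2s)-B(x-2s)+1}s\le5\alpha.\qquad∎$$

### The construction

Fix $\delta\in(0,1/10)$, and let $N$ be a large integer depending on $f$ and $\delta$. Let $\mathcal G$ be a set of integers $j\ge N$. Suppose that for each $j\in\mathcal G$ we have a nonempty finite family of windows at level $j$, with disjoint interiors, all satisfying
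$$s\ge\alpha^{-\delta}.\tag{3.1}$$
For large $N$, condition (3.1) already implies $\alpha s\ge1/\eta$.

Define a Markov chain on the integers $j\ge N$. At a state $j\in\mathcal G$, choose one of its windows uniformly at random. Then choose a branch $\phi$ of this window uniformly at random, and move to $k(\phi)$. At a state outside $\mathcal G$, stop.

Once the window is chosen, each branch has probability at most
$$C\alpha^{-2+2\delta}\le(2\alpha)^{-(2-3\delta)}.\tag{3.2}$$
By (d), each target $k$ then has probability at most $5C\alpha^{-1+2\delta}\le(2\alpha)^{-(1-3\delta)}$. By (c), a window that can lead to $k$ has $2\alpha\ge k/j$. So the transition probabilities satisfy
$$p(j,k)\le(j/k)^{1-3\delta}.\tag{3.3}$$

Fix an initial state $j_0$. An infinite path consists of states $j_n$ and branches $\phi_n:\Omega_{j_{n+1}}\to\Omega_{j_n}$, with parameters $\alpha_n$. Put
$$\Phi_n=\phi_0\circ\dots\circ\phi_{n-1},\qquad\ell_n=\prod_{i<n}(2\alpha_i)^{-1}.$$
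By (a) and (c),
$$|\Phi_n(\zeta)-\Phi_n(\zeta')|\ge\ell_n|\zeta-\zeta'|,\qquad j_n\le j_0/\ell_n.\tag{3.4}$$
The nested compact sets $\Phi_n(\Omega_{j_n})$ shrink to a point $W$. Let $K$ be the compact set of all these points. Let $\mu$ be the distribution of $W$ on the event that the chain never stops.

The points $W_n=\Phi_n^{-1}(W)$ form an orbit of $F$. They satisfy $\operatorname{Re}W_n\ge j_n\ge B^n(j_0)$ and $|L(W_n)|\ge\alpha_n/2\ge2$. Hence
$$\{e^{2\pi W}:W\in K\}\subset A^*(f).$$
Since the exponential map is locally bi-Lipschitz, it suffices to bound the dimensions of $K$ from below.

Suppose a second path, with limit $W'$, first differs from the given one in the branch $\phi_i$. By (b), $|W_i-W_i'|\ge30/\alpha_i$, so $|W-W'|>\ell_{i+1}$. Together with (3.2), this gives:

**(S)** *If $|W-W'|\le\ell_n$, then the two paths share their first $n$ branches. The probability of choosing these $n$ branches is at most $\ell_n^{2-3\delta}$.*

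We use the following standard facts [13, Proposition 2.3]. Suppose $\mu(K)>0$, and consider $\log\mu(D(W,r))/\log r$ as $r\to0$. If its lower limit is at least $d$ for all $W\in K$, then $\dim_HK\ge d$. If its upper limit is at least $d$ for all $W\in K$, then $\dim_PK\ge d$.

## 4. Dimension

### Proof of Theorem B

Every large level $j$ has a window satisfying (3.1), by the argument of Borel's growth lemma. Put $t_0=j$ and $t_{i+1}=t_i+4a(t_i)^{-\delta}$. As long as $a(t_{i+1})>(1+\eta)a(t_i)$, the steps decrease geometrically, and their sum is at most
$$\frac{4a(j)^{-\delta}}{1-(1+\eta)^{-\delta}}<1.$$
Since $a$ is bounded on $[j,j+1]$, there is a first $i$ with $a(t_{i+1})\le(1+\eta)a(t_i)$. Then $[t_i,t_{i+1}]$ is the required window.

So we can let $\mathcal G$ consist of all $j\ge N$, and then $\mu(K)=1$. By (S), $\mu(D(W,\ell_n))\le\ell_n^{2-3\delta}$ for all $W\in K$ and all $n$. Hence $\dim_PK\ge2-3\delta$. Let $\delta\to0$. ∎

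### Proof of Theorem A

Finite order implies (1.1) with $q=1$, so we prove the general statement. By (1.1) and (2.1),
$$\log a(X)\le X^{q+\delta}\qquad\text{for large }X.\tag{4.1}$$

**Step 1: good levels.** Put
$$m_j=1+\Big\lfloor\frac{\log a(j+1)-\log a(j)}{\log(1+\eta)}\Big\rfloor,\qquad\kappa=q-1+5\delta.$$
Divide $[j,j+1]$ into $2m_j$ equal intervals. On at least $m_j$ of them, $a$ grows by a factor of at most $1+\eta$. Select exactly $m_j$ such intervals. Each has $s=1/(8m_j)$. Let
$$\mathcal G=\{j\ge N:\ 8m_j\le a(j)^\delta\ \text{ and }\ m_j\le j^\kappa\}.$$
For $j\in\mathcal G$, the selected intervals are windows satisfying (3.1).

We count the integers $j\in[X,2X]$ outside $\mathcal G$, where $X\ge N$.

- If $8m_j>a(j)^\delta$, then $\log a(j+1)\ge2\log a(j)$, because $a(j)$ is large. By (4.1), this happens $O(\log X)$ times.
- By (4.1), $\sum_{X\le j\le2X}m_j=O(X^{q+\delta})$. So $m_j>j^\kappa$ happens $O(X^{1-4\delta})$ times.

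The implied constants do not depend on $N$. Summing over dyadic intervals, we get, for large $N$,
$$\sum_{k\ge N,\ k\notin\mathcal G}k^{-(1-3\delta)}=O(N^{-\delta})<1.\tag{4.2}$$

**Step 2: the chain survives with positive probability.** Start the chain from a uniformly random integer in $[N,2N)$. Let $V(k)$ be the probability that it ever visits $k$. We claim that
$$V(k)\le k^{-(1-3\delta)}.\tag{4.3}$$
Each step multiplies the state by at least 9. So $V(k)=1/N$ for $N\le k<2N$, and (4.3) holds there for large $N$.

A state $k\ge2N$ can be entered from at most one state $j<k$, since (c) requires $B(j)\le k<B(j+1)$. If there is no such state, then $V(k)=0$. Otherwise, by induction and (3.3),
$$V(k)=V(j)\,p(j,k)\le j^{-(1-3\delta)}(j/k)^{1-3\delta}.$$
This proves (4.3).

By (4.2), the chain stops with probability less than 1. So we can fix an initial state $j_0$ for which $\mu(K)>0$.

**Step 3: the measure of discs.** Put
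$$d=1+\frac{1-3\delta}{1+\kappa}\in(1,2).$$
Let $W\in K$ and $0<r\le1$. Choose $n$ with $\ell_{n+1}<r\le\ell_n$. Write
$$t=r/\ell_n,\qquad m=m_{j_n},\qquad s=1/(8m),\qquad\alpha=\alpha_n,$$
so that $t>1/(2\alpha)$.

By (S) and (3.4), a path with limit in $D(W,r)$ shares its first $n$ branches with the path of $W$, and the image of its next branch meets $D(W_n,t)$. We claim that the conditional probability of the last event is at most $Cm^{d-1}t^d$.

Suppose first that $t\ge s$. The midpoints of the windows are at least $4s$ apart, so the discs of at most $2t/s$ windows meet $D(W_n,t)$. The probability is at most $2t/(sm)=16t$. This is at most $Cm^{d-1}t^d$, since $mt\ge1/8$.

Suppose next that $t<s$. Then only the window of $\phi_n$ is relevant. If the image of a branch $\phi$ meets $D(W_n,t)$, then $D(p_\phi,40/\alpha)\subset D(W_n,101t)$. So there are at most $C(\alpha t)^2$ such branches, and the probability is at most
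$$\frac{C(\alpha t)^2}{m(\alpha s)^2}=64Cmt^2.$$
Since $mt<1$, we have $mt^2\le m^{d-1}t^d$, and the claim follows.

Now $m\le j_n^\kappa\le(j_0/\ell_n)^\kappa$ and $2-3\delta-\kappa(d-1)=d$. Therefore
$$\mu(D(W,r))\le C\ell_n^{2-3\delta}m^{d-1}t^d\le Cj_0^\kappa\,\ell_n^dt^d=Cj_0^\kappa\,r^d.$$
Hence $\dim_HK\ge d$. As $\delta\to0$, we have $d\to1+1/q$. ∎

## 5. Positive area: proof of Theorem C(i)

We work on the cylinder $\mathcal C$. Let $N$ be a large power of 2.

**Step 1: a weight.** Write $x=\operatorname{Re}w$. If $x\ge N$ and $u(w)>B(x-1)$, define $\xi\in(x-1,x]$ by $B(\xi)=u(w)$, and put
$$\chi(w)=(\xi+1-x)\,\min\Big\{1,\frac{|L(w)|^2}{\tilde a(\xi)^2}\Big\},\qquad\tilde a(\xi)=a(\xi+1)+e^{-\xi}.$$
Otherwise put $\chi(w)=0$. Thus $0\le\chi\le1$.

If $\operatorname{Re}\zeta=B(\xi)$, then Lemma 2 with $X=\xi+1$ gives
$$\sum_{F(w)=\zeta,\ \chi(w)>0}\frac{\chi(w)}{|L(w)|^2}\le\frac{B(\xi+1)-B(\xi)+e^{-\xi}}{\tilde a(\xi)^2}\le\frac1{a(\xi)}.\tag{5.1}$$

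**Step 2: the weight is close to 1 on average.** For an integer $j\ge N$, put $\Lambda_j=\log a(j+4)-\log a(j-4)$. We claim that
$$\int_{j\le\operatorname{Re}w<j+1}(1-\chi)\,dA\le C(\Lambda_j+e^{-j}).\tag{5.2}$$
We may assume $\Lambda_j\le1$. Apply Lemma 1 at $w_j$ with $s=2$. Then $\alpha=a(j)$, $\beta\le2\alpha\Lambda_j$ and $a(j-1)\ge\alpha/e$. The disc $D(w_j,2)$ covers the region of integration. In that region,
$$1-\chi(w)\le\frac{B(x)-u(w)}{a(j-1)}+2\,\frac{\beta+e^{1-j}+|L(w)-\alpha|}\alpha.\tag{5.3}$$
Indeed, if $u(w)\le B(x-1)$, then the first term on the right is at least 1. Otherwise
$$1-\chi\le(x-\xi)+2\big(1-|L|/\tilde a(\xi)\big)^+,$$
and (5.3) follows from
$$B(x)-B(\xi)\ge a(j-1)(x-\xi),\qquad\alpha\le\tilde a(\xi)\le\alpha+\beta+e^{1-j}.$$
Since $B(x)-u(w)\le\beta+|v(w)|$, Lemma 1 and (5.3) give (5.2).

Summing over $j$, we obtain, for $2^k\ge N$,
$$\int_{2^k\le\operatorname{Re}w<2^{k+1}}(1-\chi)\,dA\le C\log a(2^{k+2}).\tag{5.4}$$

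**Step 3: a majorant for the density of orbits.** Let $\rho_0=1/N$ on $\{N\le\operatorname{Re}w<2N\}$, and $\rho_0=0$ elsewhere. Put $\chi_n=\prod_{i<n}\chi\circ F^i$, interpreted as 0 once a factor vanishes. Let $\rho_n$ be the density of the image of $\chi_n\rho_0\,dA$ under $F^n$. Then
$$\rho_{n+1}(\zeta)=\sum_{F(w)=\zeta,\ \chi(w)>0}\frac{\chi(w)\rho_n(w)}{|L(w)|^2}.\tag{5.5}$$
Put $\tau_n=B^n(N/8)$. Since $\chi(w)>0$ implies $u(w)>B(\operatorname{Re}w-1)$, induction and (2.1) give
$$\rho_n(w)>0\ \Longrightarrow\ \operatorname{Re}w\ge B^n(N-2)+2\ge4\tau_n.\tag{5.6}$$

Define $g_n$ on $[\tau_n,\infty)$ by
$$g_0=\frac1N\mathbf 1_{[N/8,\,2N]},\qquad g_{n+1}(B(\xi))=\frac{g_n(\xi)}{a(\xi)}.$$
Then $g_n\,dx$ is the image of $g_0\,dx$ under $B^n$. Each $g_n$ is nonincreasing, because $a$ is nondecreasing. We claim that
$$\rho_n(w)\le g_n(\operatorname{Re}w)\qquad\text{for }\operatorname{Re}w\ge\tau_n.\tag{5.7}$$
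This is clear for $n=0$. Assume it for $n$, and let $\operatorname{Re}\zeta=B(\xi)$. Every $w$ contributing to (5.5) satisfies $\tau_n\le\operatorname{Re}w-1<\xi\le\operatorname{Re}w$. So $\rho_n(w)\le g_n(\xi)$ by monotonicity. Now (5.1) gives $\rho_{n+1}(\zeta)\le g_n(\xi)/a(\xi)$, which proves (5.7).

**Step 4: the total loss.** Suppose $\rho_n$ does not vanish identically on $\{2^k\le\operatorname{Re}w<2^{k+1}\}$. Then $2^k\ge N$ and $2^{k-1}>\tau_n$, by (5.6). By (5.4) and (5.7), the integral of $(1-\chi)\rho_n$ over this region is at most
$$Cg_n(2^k)\log a(2^{k+2})\le2C\int_{2^{k-1}}^{2^k}g_n(x)\frac{\log a(8x)}x\,dx.$$
Let $\chi_\infty=\lim\chi_n$. Summing over $k$ and $n$ gives
$$1-\int\chi_\infty\rho_0\,dA=\sum_{n\ge0}\int(1-\chi)\rho_n\,dA\le\frac CN\int_{N/8}^{2N}\sigma(t)\,dt,\tag{5.8}$$
where
$$\sigma(t)=\sum_{n\ge0}\frac{\log a(8x_n)}{x_n},\qquad x_n=B^n(t).$$

**Step 5: $\sigma(t)\to0$ as $t\to\infty$.** Since $x_n\ge9^nt$, the terms with $\log a(8x_n)\le\sqrt{x_n}$ contribute $O(t^{-1/2})$. For each remaining index $n$, (2.1) gives
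$$x_{n+2}\ge B(8x_n+1)\ge a(8x_n)>\exp\sqrt{x_n}.$$
List the corresponding values $x_n$ as $y_1<y_2<\cdots$. Then $y_{i+2}\ge\exp\sqrt{y_i}$, and so $y_{i+4}\ge\exp y_i$ for large $t$. Hence each interval $[e_m,e_{m+1})$ contains at most four of the $y_i$.

By (1.2), $\log a(8x)\le\log B(8x+1)=O(x\,\varepsilon(x))$. Therefore
$$\sigma(t)=O\Big(t^{-1/2}+\sum_{m:\ e_{m+1}>t}\varepsilon(e_m)\Big)\longrightarrow0.$$

**Conclusion.** By (5.8), the set $\{\chi_\infty>0\}$ fills a proportion $1-o(1)$ of $\{N\le\operatorname{Re}w<2N\}$ as $N\to\infty$. For $w$ in this set, $\operatorname{Re}F^n(w)\ge B^n(N-2)$. Moreover $\chi(F^n(w))\to1$, which forces $|L(F^n(w))|\to\infty$. So $e^{2\pi w}\in A^*(f)$. Summing over dyadic $N$ proves the theorem. ∎

## 6. Sharpness: proof of Theorem C(ii)

As in [6], zeros of high multiplicity create discs in the basin of 0, and we place a zero near every critical value. To reach the exact growth threshold, we group the zeros in clusters. In this section we use the coordinate $z=e^w$.

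### 6.1 A family of products

Let $\nu_0$ be a large even integer. Let $0=t_0<t_1<\cdots$ have gaps $g_l=t_l-t_{l-1}\ge20$. Put
$$r_l=e^{t_l},\qquad\nu_l=2\lceil50g_l\rceil\nu_{l-1},\qquad f(z)=z^{\nu_0}\prod_{l\ge1}\Big(1-\frac z{r_l}\Big)^{\nu_l}.$$
Since $100g_l\le\nu_l/\nu_{l-1}\le101g_l\le e^{g_l/2}$, we have
$$\sum_{l\le k}\nu_l\le2\nu_k,\qquad\nu_l\le\nu_0\sqrt{r_l},\qquad\sum_{l>k}\frac{\nu_l}{r_l}\le\frac{\nu_k}{99\,r_k}.\tag{6.1}$$
So $f$ is entire of genus zero, and $M(r)\le e^r$ for large $r$.

For $|z|\le2r_k$, the product of the factors of index $0\le l<k$ has logarithmic modulus at most
$$2\sum_{l<k}\nu_l(t_k-t_l)\le4\sum_{l=1}^kg_l\nu_{l-1}\le\frac{\nu_k}{10}.\tag{6.2}$$

Put $D_0=\overline{D(0,1/2)}$, $H_k=D(r_k,r_k/2)$ and $H=\bigcup_{k\ge1}H_k$. Let $S_1=[0,r_1]$ and $S_k=[r_{k-1},r_k]$ for $k\ge2$. Put $v_k=\max_{S_k}f$. We record four properties.

**(P1)** $f(D_0\cup H)\subset D_0$.

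On $D_0$ we have $|f|\le(e^{1/198}/2)^{\nu_0}$, by (6.1). On $H_k$, the $k$-th factor has modulus at most $2^{-\nu_k}$ and the later factors have modulus at most 1. Now apply (6.2).

**(P2)** $\log M(r_k)\le\nu_k$.

This follows from (6.1) and (6.2), since $1/10+\log2+1/99<1$.

**(P3)** $\nu_{k-1}\le\log v_k\le\nu_k/10$. The same bounds hold for the maximum on $S_k$ of any partial product containing the factors with $l\le k$.

The upper bound follows from (6.2), since the factors with $l\ge k$ lie in $[0,1]$ on $S_k$. For the lower bound, on the circle $|z|=4r_{k-1}$ we have, by (6.1),
$$\log|f(z)|\ge\nu_{k-1}(\log3-8/99)\ge\nu_{k-1}.$$
The same estimate holds for the partial products.

**(P4)** The singular values of $f$ are $0$ and the $v_k$.

The last estimate excludes finite asymptotic values. The function $f'/f=\nu_0/z+\sum\nu_l/(z-r_l)$ has no nonreal or negative zeros, and has exactly one zero in each $S_k$.

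### 6.2 The choice of zeros

We choose the $t_l$ in stages. At stage 0, take all multiples of 20 in $(0,\nu_0/2]$. At stage $k\ge1$, we choose the points in
$$T_k=(\nu_{k-1}/2,\ \nu_k/2].$$
Each stage will supply at least one point, and we maintain $20\le g_l\le t_{l-1}+20$.

At the start of stage $k$, the numbers $t_k$ and $\nu_k$ are already defined. We have $100\nu_0t_{k-1}\le2\nu_{k-1}$ and $t_k\le2t_{k-1}+20$. So, for large $\nu_0$,
$$t_k\le\nu_{k-1}/200,\qquad\nu_k\le\nu_{k-1}^2.\tag{6.3}$$
Let $e^{y_k}$ be the maximum on $S_k$ of the product of the factors chosen so far. By (P3), $\nu_{k-1}\le y_k\le\nu_k/10$. Put
$$m_k=\big\lceil1/\varepsilon(\exp(\nu_k^2))\big\rceil.$$
The sequence $m_k$ is nondecreasing, and the lower bound on $\varepsilon$ gives $m_k\le8\log\nu_{k-1}$.

At stage $k$ we take all points $y_k+20p\in(\nu_{k-1}/2+20,\ \nu_k/2]$, with $p\in\mathbb Z$, for which
$$|p|\le100m_k^2\qquad\text{or}\qquad p\bmod m_k^2\in\{0,1,\dots,m_k-1\}.\tag{6.4}$$
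For large $\nu_0$, all points with $|p|\le100m_k^2$ lie in this interval. The new gaps lie between 20 and $60m_k^2$, so $g_l\le t_{l-1}+20$ persists. This defines $f$.

**The critical values.** On $S_k$, the product of the factors chosen at stage $k$ or later lies between $1-\theta$ and 1, where by (6.1) and (6.3)
$$\theta=r_k\sum_{t_l>\nu_{k-1}/2}\frac{\nu_l}{r_l}\le2\nu_0\exp(t_k-\nu_{k-1}/4)\le\frac1{20}.$$
Hence $|\log v_k-y_k|\le0.1$. Now $y_k$ is one of the $t_l$, and $\exp D(t_l,0.4)\subset H_l$. Therefore
$$\exp D(\log v_k,0.3)\subset H.\tag{6.5}$$
So $P=D_0\cup\{v_k:k\ge1\}$ is closed, forward invariant, and contains all singular values. It follows that each $f^n$ is a covering over $\mathbb C\setminus P$.

**The growth.** Let $t$ be large. The first $t_l\ge t$ is at most $3t$, so (P2) gives
$$\log\log M(e^t)\le\log\nu_0+\sum_{0<t_l\le3t}\log(101g_l).$$
One period of the periodic pattern in (6.4) has length $20m_k^2$. It contains $m_k-1$ gaps of length 20 and one further gap, so it contributes $O(m_k)$ to the sum. Stage $k$ therefore contributes
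$$O\big(|T_k\cap[0,3t]|/m_k+m_k^2\big).$$
Only $O(\log t)$ stages occur, each with $m_k=O(\log t)$. If $\nu_k\ge\sqrt t$, then $1/m_k\le\varepsilon(e^t)$. The other intervals $T_k$ have total length at most $\sqrt t$. Since $\varepsilon(e^t)\ge1/\log t$, we get
$$\log\log M(e^t)=O\big(t\,\varepsilon(e^t)+\sqrt t+(\log t)^3\big)=O(t\,\varepsilon(e^t)).$$
This is (1.2).

### 6.3 The escaping set has area zero

Let $z\in I(f)$ and $n\ge1$. Write $f^n(z)=e^w$, and suppose that $t=\operatorname{Re}w\ge t_*$, where $t_*$ is a large constant. Choose $k$ with $t\in T_k$, and put
$$m=m_k,\qquad R=\min\{\operatorname{dist}(w,\exp^{-1}P),\ 1000m^2\}.$$
By (P1), $e^w\notin H\cup P$. Also $R=O((\log t)^2)$.

**Claim 1.** *The set $\exp^{-1}(H)\cap D(w,0.999R)$ has area at least $cR^2/m$.*

The set $\exp^{-1}(H)$ contains the disjoint discs of radius $0.4$ centred at the points of $t_l+2\pi\mathrm i\mathbb Z$, for $l\ge1$.

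Suppose $R=1000m^2$. By (6.4), at least $m$ of the $t_l$ lie within $60m^2$ of $t$. Each supplies at least $m^2$ of these discs inside $D(w,R/2)$, which proves the claim.

Otherwise $R=|w-w^*|$ for some $w^*\in\exp^{-1}P$. By (P3), $e^{w^*}=v_k$, since all other points of $\exp^{-1}P$ are too far away. There are two cases.

- If $R\ge100$, the first condition in (6.4) shows that every point of the lattice $y_k+20\mathbb Z+2\pi\mathrm i\mathbb Z$ in $D(w,R/2)$ is the centre of one of the discs. This gives area at least $cR^2$.
- If $R<100$, note that $R\ge0.3$ by (6.5). Then $D(w^*,0.3)\cap D(w,R-0.1)$ contains a disc of radius $0.1$, and $R-0.1\le0.999R$.

This proves Claim 1.

By the covering property, there is a holomorphic map $\psi:D(w,R)\to\mathbb C$ with $f^n\circ\psi=\exp$ and $\psi(w)=z$.

**Claim 2.** *The map $\psi$ is injective.*

If not, then $\psi(w')=\psi(w'+2\pi\mathrm ip)$ for two points of $D(w,R)$, where $p$ is an integer with $1\le p\le R$. Put $t'=\operatorname{Re}w'$. The map $f^{n-1}\circ\psi$ sends the segment between these points to a closed curve, which $f$ maps $p$ times around the circle of radius $e^{t'}$.

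This circle avoids $P$, so the curve traces out a Jordan curve on which $|f|=e^{t'}$. By the argument principle, its interior $U$ contains between 1 and $p$ zeros of $f$, counted with multiplicity. Let the largest of them have multiplicity $\nu_l$, so that $\nu_l\le p$. The segment $S_{l+1}$ meets $\partial U$, so $e^{t'}\le v_{l+1}$. By (P3) and (6.3),
$$t-R\le t'\le\nu_{l+1}\le\nu_l^2\le R^2.$$
This is impossible for large $t$, which proves Claim 2.

Since $f(0)=0$, the map $\psi$ omits 0. Koebe's one-quarter theorem gives $R|\psi'(w)|\le4|z|$. By Koebe's distortion theorem and Claim 1, there is a disc centred at $z$, of radius at most $C|z|$, in which $f^{-n}(H)$ has density at least $c/m$. Finally, $\nu_k^2\le\nu_{k-1}^4\le16t^4\le|f^n(z)|$, so
$$\frac1m\ge\frac12\,\varepsilon\big(\exp|f^n(z)|\big).$$

Fix $\varrho>0$, and let
$$Y=\{z\in I(f):\ |z|\le\varrho,\ \ |f^n(z)|\ge e^{t_*}\text{ for all }n\ge0\}.$$
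Since $M(r)\le e^r$ for large $r$, there is an integer $n_0$ with $\exp|f^n(z)|\le e_{n+n_0}$ for all $z\in Y$ and all $n$. For fixed $n\ge1$, apply Vitali's covering lemma to the discs just constructed about the points of $Y$. They all lie in one disc $D^*$, independent of $n$, and we obtain
$$\operatorname{area}\big(f^{-n}(H)\cap D^*\big)\ge c\,\varepsilon(e_{n+n_0})\operatorname{area}Y.$$
By (P1) and $H\cap D_0=\emptyset$, the sets $f^{-n}(H)$ are pairwise disjoint. Since $\sum\varepsilon(e_n)=\infty$, it follows that $\operatorname{area}Y=0$.

The set $I(f)$ is a countable union of iterated preimages of such sets $Y$. So it has area zero. ∎
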